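\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{open}[theorem]{Open question}

\newcommand{\N}{\mathbb{N}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\res}{{\upharpoonright}}
\newcommand{\leT}{\le_{\mathrm{T}}}
\newcommand{\dg}[1]{\mathbf{#1}}

\title{Chains and strong minimal covers in the Turing degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 03D28; Secondary 03D30, 03E15}
\keywords{Turing degrees, strong minimal covers, Spector's problem, cupping, chains}

\begin{document}

\begin{abstract}
We study Spector's problem of characterizing the Turing degrees that have a strong minimal cover. We show that the strong minimal covers of a degree can be prescribed: for every $G_\delta$ set of reals there is a minimal degree whose strong minimal covers are indexed by that set, and which cups to every other degree above it. Consequently, having a strong minimal cover is a complete analytic property, so it has no arithmetical, or even Borel, characterization. We also obtain degrees with exactly $\kappa$ strong minimal covers for every $\kappa\le\aleph_0$, and a degree below $\dg{0}''$ that has strong minimal covers but no hyperarithmetical one.
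\end{abstract}

\maketitle

\section{Introduction}

Turing reducibility orders the reals by their computational content. Much of what is known about the resulting degrees comes from constructions of initial segments, in which all the degrees of the segment are built together. Far less is known about when a given initial segment can be continued.

In a partial order, $b$ is a \emph{minimal cover} of $a$ if $a<b$ and nothing lies strictly between them. It is a \emph{strong minimal cover} of $a$ if $\{x: x<b\}=\{x: x\le a\}$. A \emph{minimal degree} is a minimal cover of $\dg{0}$. In an upper semilattice, $a$ \emph{cups to} $c>a$ if $a\vee d=c$ for some $d<c$, and $a$ has the \emph{cupping property} if it cups to every $c>a$. Clearly $a$ does not cup to any strong minimal cover of $a$.

Strong minimal covers in the Weihrauch lattice are completely understood. Building on work of Dyment \cite{Dyment}, Lempp, Miller, Pauly, Soskova and Valenti \cite{LMPSV} proved that they are the degrees of the restrictions of the identity to a single point, and that no degree has more than one. Lempp, Marcone and Valenti \cite{LMV} then studied which chains and antichains of Weihrauch degrees can be extended, with minimal covers in the Turing degrees among their tools. The Turing degrees themselves occur upside down in the Weihrauch lattice, as the set of all its strong minimal covers. Spector \cite{Spector} showed in 1956 that every Turing degree has a minimal cover, and the task of characterizing those with a strong minimal cover is known as \emph{Spector's problem} \cite{Ish}. For a minimal degree $\dg{a}$, it asks whether the chain $\dg{0}<\dg{a}$ extends to a three-element chain that is still an initial segment.

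Work on Spector's problem has produced sufficient conditions on both sides. A degree has a strong minimal cover if it is c.e.\ traceable (Ishmukhametov \cite{Ish}), if it is hyperimmune-free and not fixed-point-free (Lewis \cite{Lewis}), or if it is $2$-random (Barmpalias, Day and Lewis-Pye \cite{BDL}). It has the cupping property if it is PA (Ku\v{c}era \cite{Kucera}) or array noncomputable (Downey, Jockusch and Stob \cite{DJS}). For c.e.\ degrees, Ishmukhametov's condition is also necessary. All these conditions are arithmetical.

We show that no conditions of this kind can solve the problem. Our main result (Theorem~\ref{thm:main}) assigns to each code for a $G_\delta$ set, continuously, a minimal degree whose strong minimal covers are in bijection with that set and which cups to every other degree above it. Hence having a strong minimal cover is a complete analytic property, and the cupping property is complete coanalytic (Corollary~\ref{cor:complete}).

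The theorem also determines the possible numbers of strong minimal covers of a degree: they are $0,1,2,\dots,\aleph_0$ and $2^{\aleph_0}$, and each occurs for a minimal degree (Corollary~\ref{cor:number}). The value $0$ gives a negative answer to Yates's question whether every minimal degree has a strong minimal cover (see \cite{Lewis}), but our concern is with creating some covers while excluding all others. We know of no earlier example of a degree with a non-zero countable number of strong minimal covers. Finally, the covers of a degree can be far more complicated than the degree itself (Corollary~\ref{cor:hyp}), and an ideal containing $\dg{0}''$ is correct about their existence exactly when it is a $\beta$-model (Corollary~\ref{cor:beta}).

\subsection{Background}

We write $\preceq$ for the initial segment relation, $[T]$ for the set of infinite paths of a tree $T$, and $[w]$ for the set of infinite binary sequences extending $w$. For $Q\subseteq 2^{<\N}$, let
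\[ Q^\infty:=\{\alpha\in 2^\N : \alpha\res s\in Q \text{ for infinitely many } s\}. \]
These are exactly the $G_\delta$ subsets of $2^\N$.

The following classical facts are used only in the corollaries. The set of ill-founded trees on $\N$ is complete analytic, hence not Borel, and every uncountable Borel set has size $2^{\aleph_0}$ \cite[27.1 and 13.6]{Kechris}. There is an ill-founded computable tree on $\N$ with no hyperarithmetical path, and for each computable ordinal $\gamma$ there is a computable tree on $\N$ whose only path has degree $\dg{0}^{(\gamma)}$ \cite[Chapters II and III]{Sacks}.

Our minimal degree will be that of a pair of trees $A=(T,S)$. The tree $T$ is perfect and is used for cupping, as in \cite{Lewis}: every real above $A$ is equivalent to the join of $A$ with a path of $T$, and this is a proper cupping if the path does not compute $A$. The tree $S$ has dead ends, and each of its paths is computable in $A$ or yields a minimal cover of $A$. Every noncomputable real below one of these covers will compute $A$ or a path of $T$. Everything then depends on which paths of $T$ compute $A$, and this is what the construction controls.

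We force with small c.e.\ sets of forbidden strings, following Kumabe and Lewis \cite{KL} and Khan and Miller \cite{KM}. Cai, Greenberg and McInerney \cite{CGM} used such a forcing to build a degree together with a strong minimal cover. The combination of strategies in Lemma~\ref{lem:window} is modelled on an argument of Marks \cite{Marks}. Changing one coordinate at a time, as in Lemma~\ref{lem:separate}, is familiar from constructions of initial segments \cite{Lerman}. No result from these works is assumed.

\section{Some results on small sets and conditions}

A \emph{scale} on a finite set is a non-empty family of its subsets that is closed under taking subsets. The members of the scale are called \emph{small}. A set is \emph{$k$-small} if it is a union of $k$ small sets, and \emph{$k$-large} otherwise; \emph{large} means $1$-large. We apply these words to an arbitrary set by intersecting it with the underlying set of the scale.

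Scales can be iterated. Consider a finitely branching forest, divided into levels, with a scale on the set of successors of each vertex. Let $U$ be a set of vertices on one level. For $v$ on that level, $U$ is \emph{small above $v$} if $v\notin U$. For $v$ on an earlier level, $U$ is \emph{small above $v$} if the successors of $v$ above which $U$ is not small form a small set.

\begin{proposition}\label{prop:scales}
\begin{enumerate}
\item The subsets of a given level that are small above $v$ form a scale. We use ``$k$-small above $v$'' and ``$k$-large above $v$'' for this scale.
\item Fix a level between those of $v$ and $U$. Then $U$ is small above $v$ iff the set of vertices on that level above which $U$ is large is small above $v$.
\item If the set of all successors of each vertex is $k$-large, then every later level is $k$-large above $v$.
\end{enumerate}
\end{proposition}
\begin{proof}
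Items (1) and (2) follow by induction on the number of levels. For (3), given $k$ sets small above $v$, pass repeatedly to a successor above which all of them are small.
\end{proof}

\subsection{Histories and conditions}

By recursion on $t$ we define a finite set $H_t$ of \emph{histories of height $t$}, a number $K_t$, and a coloring $c_t$ of the pairs of distinct numbers below $K_t$ by members of $H_t$. A \emph{node of height $t$} is an element of $N_t:=\prod_{s<t}\{0,\dots,K_s-1\}$. A history $h\in H_t$ is a pair $(T_h,S_h)$, where $T_h$ is a tree of nodes and $S_h$ is a tree of binary strings, all of length at most $t$. The members of $T_h$ of length $t$ are the \emph{leaves} of $h$, and those of $S_h$ are its \emph{buds}.

In the only history of height $0$, both trees consist of the empty string. A history of height $t+1$ is obtained from some $h\in H_t$ by giving each bud zero, one or two immediate extensions, and giving each leaf $\sigma$ exactly two immediate extensions $\sigma i,\sigma i'$, subject to
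\begin{equation}\label{eq:coding}
c_t(\{i,i'\})=h.
\end{equation}
To choose $K_t$ and $c_t$, put
\[ r_e:=2^{2^e},\qquad M_t:=|N_t|\cdot|H_t|\cdot 3^{2^t}\cdot 2^{t+1},\qquad D_t:=2^{M_t}(M_t+2)^2. \]
Note that $r_{e+1}=r_e^2$. Take $K_t=m_t\, r_{tD_t}$ with $m_t\ge2$, and $c_t$ such that every set of $m_t$ numbers below $K_t$ contains pairs of all colors. A random coloring fails with probability at most $2^{K_t}|H_t|(1-1/|H_t|)^{\binom{m_t}{2}}$, which is less than $1$ for large $m_t$. So $m_t$ and $c_t$ can be found by search.

An \emph{infinite history} $A$ is an increasing sequence of histories $A\res t\in H_t$, viewed as an element of $\N^\N$. It determines trees $T_A$ and $S_A$. For a finite or infinite binary sequence $w$, we write $T_A(w)$ for the node or path of $T_A$ reached by turning left or right according to $w$, and similarly $T_h(w)$.

\begin{lemma}\label{lem:subset}
If $Y$ computes an infinite subset of $T_A$, then $Y$ computes $A$ or a path of $T_A$.
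\end{lemma}
\begin{proof}
The downward closure of the subset is an infinite $Y$-c.e.\ subtree of $T_A$. If it has infinitely many branching nodes, then $Y$ computes $A$ by \eqref{eq:coding}. Otherwise it consists of a single path above some node, and $Y$ computes this path.
\end{proof}

\begin{definition}
A \emph{condition} $p$ consists of the following data. The set $B$ is c.e., and everything else is computable, with finite sets given canonically.
\begin{itemize}
\item A number $j$ and an infinite sequence of \emph{levels} $j\le t_0<t_1<\cdots$. We put $d(t):=(t-j)D_t$.
\item A set $P$ of histories whose heights are levels, closed under restriction to levels, with a single member of height $t_0$, the \emph{stem}.
\item A scale on the successors of each node of height $t_n$, and a scale on the successors of each $h\in P$ of height $t_n$. Here the \emph{successors} are the extensions in $N_{t_{n+1}}$, respectively in $P\cap H_{t_{n+1}}$.
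\item A labelling of the buds of the stem, called \emph{roots}, as \emph{active} or \emph{frozen}.
\item For each $h\in P$, a labelling of its leaves as \emph{free} or \emph{tied}.
\item A set $B\subseteq P$ of \emph{bad} histories.
\end{itemize}
A \emph{pattern} for $h\in P$ is a map $\pi$ from the buds of $h$ to $\{0,1,2\}$ that has value $1$ above the frozen roots and does not vanish identically above any root. An extension $g$ of $h$ \emph{has pattern $\pi$ over $h$} if it has exactly $\pi(\xi)$ buds above each bud $\xi$ of $h$. It is a \emph{straight} extension if this holds for the constant pattern $1$.

A \emph{box} for $h$ assigns to each free leaf $\sigma$ of $h$ a large set $U_\sigma$ of successors of $\sigma$. A successor of $h$ \emph{lies in} the box if, for each free $\sigma$, all its leaves above $\sigma$ belong to $U_\sigma$. We require the following.
\begin{enumerate}
\item[(C1)] There is at least one root. Each $h\in P$ has at least one bud above every root, and exactly one above every frozen root.
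\item[(C2)] If $g\in P$ extends $h\in P$, then the leaves of $g$ above free leaves of $h$ are free.
\item[(C3)] The set of all successors of a node of height $t$ is $r_{d(t)}$-large.
\item[(C4)] For $h\in P$ of height $t$, the successors of $h$ that have a given pattern and lie in a given box form an $r_{d(t)}$-large set.
\item[(C5)] The set $B$ is closed under extension in $P$ and does not contain the stem. The bad successors of each $h\in P\setminus B$ form a small set.
\end{enumerate}
\end{definition}

The scale of a node does not depend on the history. This is what will keep a path through a free leaf from computing $A$.

The \emph{initial condition} has $j=0$, all numbers as levels, an active root, no tied leaves and $B=\emptyset$. Its set $P$ consists of all histories with a bud. A set of successors of a node of height $t$ is small if it has fewer than $m_t$ elements, and a set of successors of a history is small only if it is empty. Then (C3) and (C4) hold by the choice of $K_t$ and $c_t$.

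By (C4) and (C5), every non-bad history has a non-bad successor with any given pattern. Hence the set $[p]$ of infinite histories whose restrictions to levels lie in $P\setminus B$ is non-empty and compact. By (C5) and induction, the bad histories on any later level are small above every non-bad history.

A condition $q$ \emph{extends} $p$ if its levels are levels of $p$, $P^q\subseteq P^p$, $B^q\supseteq B^p\cap P^q$, tied leaves remain tied, and every active root of $q$ extends an active root of $p$. In this case $[q]\subseteq[p]$. The extension is \emph{plain} if no further leaves are tied and $q$ has exactly one active root above each active root of $p$.

Given $h\in P\setminus B$, we can \emph{restrict} $p$ to $h$. We make $h$ the stem, choose some of its buds above active roots to be the new active roots, and freeze the other buds. We keep the extensions of $h$ whose restrictions to the remaining levels all satisfy the new (C1). This gives an extension of $p$, because every new pattern is an old pattern.

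Before applying any of the results below, we tacitly make a plain restriction to a successor of the stem if this is needed to have $t_0>j$. Thus $d(t)\ge D_t$ at every level, and $d(t')\ge d(t)+2$ for levels $t'>t$.

\subsection{Blocks}

Fix a condition $p$ and levels $t<t'$. A \emph{system} $\K$ assigns to each $\sigma\in N_t$ a scale $\K_\sigma$ on its extensions in $N_{t'}$, containing all sets that are small above $\sigma$. We write $\K\subseteq\K'$ for componentwise inclusion. A \emph{$\K$-box} for $h\in P\cap H_t$ is defined like a box, using $\K_\sigma$-large sets. We say that:
\begin{itemize}
\item $\K$ is \emph{$e$-wide} if, for every $\sigma$, the set of all its extensions in $N_{t'}$ is $r_e$-large for $\K_\sigma$;
\item $\K$ \emph{$e$-accepts} a set $E\subseteq P\cap H_{t'}$ of extensions of $h$ if, for every $\K$-box for $h$, the members of $E$ lying in it form a set that is $r_e$-large above $h$.
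\end{itemize}
Acceptance is preserved when $\K$ grows or $e$ decreases, and it depends only on the scales at the leaves of $h$.

A \emph{block} from $t$ to $t'$ is a pair $(G,\K)$, where $G\subseteq P\cap H_{t'}$ and $\K$ is a system. Let $G(h,\pi)$ be the set of members of $G$ with pattern $\pi$ over $h$. The block has \emph{strength $e$}, where $0\le e\le d(t)$, if $\K$ is $e$-wide and $e$-accepts $G(h,\pi)$ for all $h\in P\cap H_t$ and all patterns $\pi$. This is a decidable property.

The \emph{concatenation} of $(G,\K)$ with a block $(G',\K')$ from $t'$ to $t''$ is the following block from $t$ to $t''$. Its histories are the members of $G'$ that are straight extensions of members of $G$. A set $U$ is small at $\sigma$ if $\{\tau: U\text{ is $\K'_\tau$-large}\}$ is $\K_\sigma$-small.

\begin{lemma}\label{lem:concat}
The concatenation of two blocks of strength $e$ has strength $e$.
\end{lemma}
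\begin{proof}
By Proposition~\ref{prop:scales}, the new scales form an $e$-wide system. Let $h$, $\pi$, a box $(U_\sigma)$ and $r_e$ sets small above $h$ be given. First choose $g\in G(h,\pi)$ above which all these sets are small, and such that $U_\sigma$ is $\K'_\tau$-large for every leaf $\tau$ of $g$ above a free leaf $\sigma$ of $h$. These leaves $\tau$ are free by (C2). So $G'$ contains a straight extension of $g$ that lies in $(U_\sigma)$ and avoids the given sets.
\end{proof}

The \emph{full} block from $t$ to $t'$ has $G=P\cap H_{t'}$, and $\K_\sigma$ consists of the sets small above $\sigma$. By (C3), (C4) and Lemma~\ref{lem:concat}, it has strength $d(t)$. A \emph{lengthening} of a block is the block itself or its concatenation with a full block, so lengthening preserves strength. An \emph{improvement} is obtained from a lengthening by shrinking $G$ and enlarging $\K$. By Proposition~\ref{prop:scales}(2), an improvement of an improvement is an improvement.

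Suppose that from each level $t$ we can compute a block $(G,\K)$ of strength $d(t)-D_t$ starting at $t$. The \emph{fusion} of these blocks is the following plain extension of $p$. It has the same stem and roots, and $j+1$ in place of $j$. Its next level after $t$ is the end of the block starting at $t$. The nodes of height $t$ get the scales $\K_\sigma$. The successors of $h$ are the members of $\bigcup_\pi G(h,\pi)$, with the scale of sets that are small above $h$ in $p$. Tied leaves and bad histories are inherited.

\begin{lemma}\label{lem:partition}
Let $e\ge1$, and let $\K$ be $e$-wide and $e$-accept a set $E_0\cup E_1$ of extensions of $h$. Then there is an $(e-1)$-wide $\K'\supseteq\K$ that $(e-1)$-accepts $E_0$ or $E_1$. In particular, if a block has strength $e$ and $G(h,\pi)$ is divided into two parts, then some improvement of strength $e-1$ retains only one of the parts.
\end{lemma}
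\begin{proof}
Put $m:=r_{e-1}$. The $m$-small sets of the scales $\K_\sigma$ form an $(e-1)$-wide system. If it $(e-1)$-accepts $E_0$, we are done. Otherwise there is a box $(U_\sigma)$ of $m$-large sets such that the members of $E_0$ in it are $m$-small above $h$. For the free leaves $\sigma$ of $h$ put $\K'_\sigma:=\{W: W\cap U_\sigma\in\K_\sigma\}$, and leave the other scales unchanged. This system is $(e-1)$-wide. If $(W_\sigma)$ is a $\K'$-box, then $(W_\sigma\cap U_\sigma)$ is a $\K$-box. In the latter, $E_0\cup E_1$ is $m^2$-large and $E_0$ is $m$-small. Since $2m\le m^2$, the set $E_1$ is $m$-large there.
\end{proof}

We also need to follow individual buds through a block. Write $g[i]$ for the $i$-th bud of $g$ in lexicographic order, counting from $0$. A \emph{slot} at level $t$ is a triple $(h,\pi,i)$, where $h\in P\cap H_t$, $\pi$ is a pattern for $h$, and $i<\sum_\xi\pi(\xi)$. For $g$ with pattern $\pi$ over $h$, the bud of $h$ below $g[i]$ depends only on the slot. We say that the slot lies \emph{above} that bud and above its root. There are at most $M_t$ slots at level $t$.

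\subsection{Avoiding and attaining events}

A set $E$ of successors of $g\in P$ is \emph{$k$-negligible} if there are $k$-small sets $W_\nu$ of successors of the free leaves $\nu$ of $g$ such that the members of $E$ with no leaf in $\bigcup_\nu W_\nu$ form a $k$-small set. The $k$-negligible sets form a scale, and iterating these scales defines \emph{$k$-negligible above $g$}. If $g$ has height $s$ and $k<r_{d(s)}$, then the complement of each $W_\nu$ is large by (C3). So (C4) gives:
\begin{equation}\label{eq:pattern}
\text{the successors of $g$ with a given pattern are not $k$-negligible.}
\end{equation}

A \emph{position} is a triple $(h,\xi,\eta)$, where $h\in P$ and $\xi,\eta$ are buds of $h$. A position $(g,\xi',\eta')$ \emph{extends} it if it does so in each coordinate, and $\xi'=\eta'$ in case $\xi=\eta$. An \emph{event} is a computable set of positions closed under extension.

Fix an event $V$ and a position $(h,\xi,\eta)$ of height $t$. Each straight extension $g\in P$ of $h$ carries exactly one position extending $(h,\xi,\eta)$. Call $g$ a \emph{success} if $g$ is bad or this position is in $V$. We say that $V$ is \emph{attainable} from $(h,\xi,\eta)$ if the successes on some level are not $r_{d(t)-2}$-negligible above $h$. This is a $\Sigma^0_1$ property, and it holds trivially if $h$ is bad. Straight extensions of successes are successes. So, by \eqref{eq:pattern}, if the successes on one level are not $r_{d(t)-2}$-negligible above some $g\succeq h$, the same is true on every later level.

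The next two lemmas form the dichotomy on which the construction rests.

\begin{lemma}\label{lem:avoid}
Suppose that $V$ is not attainable from $(h,\xi,\eta)$, and choose one bud of $h$ above each active root. Then $p$ has a plain extension $q$, with stem $h$ and the chosen buds as active roots, such that no position $(g,\xi',\eta')\in V$ with $g\in P^q\setminus B^q$ extends $(h,\xi,\eta)$.
\end{lemma}
\begin{proof}
Let $t$ be the height of $h$ and $k:=r_{d(t)-2}$. Let $B^*$ be the c.e.\ set of all $g\succeq h$ in $P$ above which the successes on some level are not $k$-negligible. Then $h\notin B^*$. If $g\notin B^*$, its successors in $B^*$ form a $k$-negligible set, because one level witnesses the membership of all of them.

Suppose that $g$ has a bud above every bud of $h$, and that $g$ is bad or carries a position $(g,\xi',\eta')\in V$ extending $(h,\xi,\eta)$. Take a pattern with values $0$ and $1$ that keeps exactly one bud above each bud of $h$, including $\xi'$ and $\eta'$ in the second case. Every successor of $g$ with this pattern is a success. Hence $g\in B^*$ by \eqref{eq:pattern}.

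Restrict $p$ to $h$, declare bad all extensions of members of $B^*$, and replace $j$ by $j+1$. At a level $s$, put $m:=r_{d(s)-2}\ge k$, where $d$ refers to $p$. The new small sets of successors of a node are the old $m^3$-small sets. The new small sets of successors of a history are the $k$-negligible sets. Then (C5) holds, and it remains to check (C3) and (C4) with $m$ in place of $r_{d(s)}=m^4$. The first is immediate. For the second, take a new box and $m$ many $k$-negligible sets, and remove from the box all the witnesses $W_\nu$ to their negligibility. As $mk+1\le m^3$, what remains is an old box. The successors in it with a given pattern form an $m^4$-large set in the old scale, whereas those belonging to the negligible sets form an $mk$-small set.
\end{proof}

If an event is attainable, we would like to enter it. The difficulty is that the way into the event may depend on the history, and so reveal the history to every path. We therefore provide many intervals of levels, called windows, and enter the event during only one of them. A suitable system of scales lets us choose the window after seeing the box.

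\begin{lemma}\label{lem:window}
Let $\beta$ be a block of strength $e$ from $t$ to $t'$, and let $(h,\pi,i)$ and $(h,\pi,i')$ be slots at level $t$, possibly equal. Suppose that $V$ is attainable from $(g,g[i],g[i'])$ for every $g\in P$ with pattern $\pi$ over $h$. Then $\beta$ has an improvement $(G,\K)$ of strength $e$ such that every $g\in G(h,\pi)$ is bad or satisfies $(g,g[i],g[i'])\in V$. Such an improvement can be found by search.
\end{lemma}
\begin{proof}
Put $k:=r_e$ and $\ell:=k2^{t'}$. Note that $k\le r_{d(s)-2}$ for all levels $s\ge t'$. So there are levels $t'=s_0<\dots<s_\ell$ such that, for each $n<\ell$ and each $g\in P\cap H_{s_n}$ with pattern $\pi$ over $h$, the successes for $(g,g[i],g[i'])$ of height $s_{n+1}$ are not $k$-negligible above $g$. The $n$-th \emph{window} is the interval $[s_n,s_{n+1})$.

For $U\subseteq N_{s_\ell}$ and $n<\ell$, define the \emph{$(U,n)$-good} nodes on the levels from $s_\ell$ down to $s_0$ as follows.
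\begin{itemize}
\item A node of height $s_\ell$ is good if it is in $U$.
\item A node with height in the $n$-th window is good if its successors that are not good form a $k$-small set.
\item Any other node is good if its good successors form a large set.
\end{itemize}
For $\tau\in N_{t'}$, let $\LL_\tau$ consist of the sets $U$ of extensions of $\tau$ such that $\tau$ fails to be $(U,n)$-good for at least $k$ values of $n$. Goodness is monotone in $U$. By induction, $U$ is large above every $(U,n)$-good node, since the complement of a $k$-small set of successors is large. So $\LL$ is a system from $t'$ to $s_\ell$.

\smallskip
\textbf{Claim 1:} The system $\LL$ is $e$-wide.

Let $U_1,\dots,U_k\in\LL_\tau$. Choose distinct $n_1,\dots,n_k$ such that $\tau$ is not $(U_v,n_v)$-good for any $v$. Suppose that a node $\nu$ of height below $s_\ell$ has this same property. If its height is outside the $n_v$-th window, its $(U_v,n_v)$-good successors form a small set. Its height is inside the $n_v$-th window for at most one $v$, and for that $v$ the successors that are not good form a $k$-large set. The set of all successors is $k$-large too. In either case some successor of $\nu$ is not $(U_v,n_v)$-good for any $v$. Starting from $\tau$, we reach a node of height $s_\ell$ outside $U_1\cup\dots\cup U_k$.

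\smallskip
\textbf{Claim 2:} If $g\in P\cap H_{t'}$ has pattern $\pi$ over $h$, then $\LL$ $e$-accepts the set of successes for $(g,g[i],g[i'])$ of height $s_\ell$.

Let $(U_\tau)$ be an $\LL$-box for $g$, and let $E_1,\dots,E_k$ be small above $g$. The history $g$ has at most $2^{t'}$ free leaves $\tau$, and each fails to be $(U_\tau,n)$-good for fewer than $k$ values of $n$. So we can fix $n<\ell$ for which all of them are good. We extend $g$ level by level. We keep each $E_v$ small above the current history, and we keep every leaf above a free leaf $\tau$ of $g$ a $(U_\tau,n)$-good node. All these leaves are free by (C2).

Outside the $n$-th window, the good successors of each such leaf form a large set. So (C4) provides a suitable straight successor.

Let $g^*$ be the history reached at height $s_n$, and let $E^*$ be the set of successes for $(g^*,g^*[i],g^*[i'])$ of height $s_{n+1}$. Inside the window we also maintain that $E^*$ is not $k$-negligible above the current history. The successors preserving this do not form a $k$-negligible set. For each leaf $\nu$ under consideration, the set $W_\nu$ of its successors that are not good is $k$-small. After discarding the successors with a leaf in some $W_\nu$, we are therefore left with a $k$-large set. It has a member above which every $E_v$ is small.

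We leave the window at a member of $E^*$ and continue straight. The final history is a success, lies in the box, and avoids every $E_v$. This proves the claim.

\smallskip
Take the full block from $t'$ to $s_\ell$ and replace its system by $\LL$. For each $g$ as in Claim~2, delete the straight extensions of $g$ that are not successes. By the claims, the resulting block has strength $e$. The concatenation of $\beta$ with this block is the required improvement. Its required properties are c.e., so it can be found by search.
\end{proof}

\section{The degrees below a path of $S$}\label{sec:below}

In this section $p$ is a condition and $\rho$ is an active root of $p$. Suppose that an extension $q$ has exactly one active root above $\rho$. We say that $q$ \emph{forces at $\rho$} a property of pairs $(A,X)$ if the property holds for all $A\in[q]$ and all $X\in[S_A]$ extending that root.

We present a $\{0,1\}$-valued Turing functional $\Phi(A,X)$ as a computable monotone map $(g,\xi)\mapsto\Phi(g,\xi)\in2^{<\N}$, where $\xi$ is a bud of the history $g$. A \emph{name at $\rho$} is a computable monotone map $F$ of this kind, defined for $g\in P$ and $\xi\succeq\rho$, such that $|F(g,\xi)|$ is at most the height of $g$ and tends to infinity with it, uniformly in $g$ and $\xi$. A name remains a name in every extension.

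\begin{lemma}\label{lem:total}
For each functional $\Phi$, some plain extension forces at $\rho$ that $\Phi(A,X)$ is partial, or some plain extension has a name $F$ and forces at $\rho$ that $\Phi(A,X)=F(A,X)$.
\end{lemma}
\begin{proof}
Let $V_n$ be the event consisting of all $(g,\xi,\eta)$ with $|\Phi(g,\xi)|>n$. If some $V_n$ is not attainable from some $(h,\xi,\xi)$ with $\xi\succeq\rho$, apply Lemma~\ref{lem:avoid} with $\xi$ active. This forces partiality.

Otherwise, start at each level $t$ with a full block, and apply Lemma~\ref{lem:window} to $V_t$ and each slot above $\rho$ in turn. In the fusion, $|\Phi(g,\xi)|\ge n$ whenever $g$ is a non-bad history on the $n$-th level and $\xi\succeq\rho$. Define $F(g,\xi)\in 2^n$ on the $n$-th level by recursion. It is $\Phi(g,\xi)\res n$ if this string exists and extends the value on the preceding level. Otherwise it is the preceding value followed by $0$.
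\end{proof}

The next two lemmas will make the paths through active roots pairwise distinct minimal covers of $A$.

\begin{lemma}\label{lem:cover}
Let $F$ be a name at $\rho$. Some plain extension forces at $\rho$ that $F(A,X)\leT A$, or some plain extension forces at $\rho$ that $X\leT A\oplus F(A,X)$.
\end{lemma}
\begin{proof}
Let $V$ consist of all $(g,\xi,\eta)$ such that $\xi,\eta\succeq\rho$ and $F(g,\xi)$, $F(g,\eta)$ are incomparable. Suppose that $V$ is not attainable from some $(h,\xi,\eta)$ with distinct $\xi,\eta\succeq\rho$. Apply Lemma~\ref{lem:avoid} with $\xi$ active, so that $\eta$ is frozen. For $A\in[q]$, the tree $S_A$ has a unique path $X'$ above $\eta$, and $X'\leT A$ by (C1). Every path $X$ above $\xi$ satisfies $F(A,X)=F(A,X')\leT A$.

Otherwise, start at each level with a full block and apply Lemma~\ref{lem:window} to all pairs of distinct slots $(h,\pi,i)$, $(h,\pi,i')$ above $\rho$. In the fusion, distinct buds above $\rho$ of a non-bad history have incomparable values under $F$. So $A\oplus F(A,X)$ computes $X$.
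\end{proof}

\begin{lemma}\label{lem:distinct}
Let $F$ be a name at $\rho$, and let $\rho'\ne\rho$ be an active root. Some plain extension forces at $\rho$ that $F(A,X)$ does not extend the new active root above $\rho'$.
\end{lemma}
\begin{proof}
Take a non-bad successor of the stem with two buds above $\rho'$ and one above each other root. Extend it straight to a non-bad $h$ with $|F(h,\xi)|\ge t_1$, where $\xi$ is the bud above $\rho$. One of the two buds of $h$ above $\rho'$ is incomparable with $F(h,\xi)$. Make a plain restriction to $h$ in which this bud is active.
\end{proof}

The last lemma of this section concerns what $F(A,X)$ computes without the help of $A$.

\begin{lemma}\label{lem:separate}
Let $F$ be a name at $\rho$. Some plain extension forces at $\rho$ that $F(A,X)$ is computable, or some plain extension forces at $\rho$ that $F(A,X)$ computes an infinite subset of $T_A$.
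\end{lemma}
\begin{proof}
All slots in this proof lie above $\rho$. For a block $(G,\K)$, a slot $z=(h,\pi,i)$ and a clopen $O\subseteq2^\N$, let
\[ G(z,O):=\{g\in G(h,\pi) : [F(g,g[i])]\subseteq O\}. \]
The block \emph{puts $z$ in $O$} if $G(z,O)=G(h,\pi)$. It \emph{separates} two slots if it puts them in complementary clopen sets. Both properties pass to improvements. Given $O$, every long enough lengthening satisfies $G(h,\pi)=G(z,O)\cup G(z,O^c)$.

At a level $t$, run the following procedure. Start with a full block. Go through the non-empty sets $\ZZ$ of slots at level $t$ whose histories are pairwise distinct and have no leaf common to all of them. Suppose that $\ZZ$ is reached with a block $\beta$ of strength $e$, and put $e':=e-(M_t+2)^2$. Search for an improvement of $\beta$ of strength $e'$ that separates two members of $\ZZ$, and simultaneously wait for a history occurring in $\ZZ$ to be enumerated into $B$. In the first case, continue with the improvement. In the second, mark that history and continue with $\beta$. There are at most $2^{M_t}$ sets $\ZZ$, so the strength never falls below $d(t)-D_t\ge0$.

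Suppose first that the procedure halts at every level, and let $q$ be the fusion. Let $Y=F(A,X)$, where $A\in[q]$ and $X\in[S_A]$ extends $\rho$. For a level $t$ of $q$ with block $(G,\K)$, the real $Y$ computes the set of slots $(h,\pi,i)$ such that $h$ is unmarked and $F(g,g[i])\prec Y$ for some $g\in G(h,\pi)$. No two of these slots are separated. Hence their histories have a common leaf, as otherwise one slot for each of these histories would form a set $\ZZ$ that the procedure has treated. One of the histories is $A\res t$. So $Y$ computes a node of $T_A$ of height $t$, uniformly in $t$.

Suppose now that the procedure gets stuck at some $\beta$, $e$ and $\ZZ$. Then no history occurring in $\ZZ$ is bad. Fix $z_0=(h,\pi,i)\in\ZZ$. Call a clopen set $O$ \emph{$m$-possible} if some improvement of $\beta$ of strength $m$ puts $z_0$ in $O$.

\smallskip
\textbf{Claim:} There is no $O$ such that both $O$ and $O^c$ are $(e-2)$-possible.

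Suppose otherwise. After lengthening the two witnesses, we have a lengthening $(G,\K)$ of $\beta$ and $(e-2)$-wide systems $\K^0,\K^1\supseteq\K$ that $(e-2)$-accept $G(z_0,O)$ and $G(z_0,O^c)$, respectively. We may assume that all values of $F$ on $G$ decide membership in $O$. List $N_t$ as $\sigma_1,\dots,\sigma_N$. For $0\le n\le N$, let $\K^{(n)}$ use the scales of $\K^1$ at $\sigma_1,\dots,\sigma_n$ and those of $\K^0$ elsewhere.

For each $n$ and each $z\in\ZZ$ in turn, apply Lemma~\ref{lem:partition} to $\K^{(n)}$ and the sets $G(z,O)$, $G(z,O^c)$. Replace the scales of $\K^0$ and $\K^1$ that occur in $\K^{(n)}$ by their enlargements. There are at most $(M_t+1)M_t$ steps, each lowering the parameter by one and preserving earlier acceptances. At the end every $\K^{(n)}$ is $e'$-wide and, for each $z\in\ZZ$, it $e'$-accepts $G(z,O)$ or $G(z,O^c)$.

No $\K^{(n)}$ can $e'$-accept both $G(z,O)$ and $G(z',O^c)$ for distinct $z,z'\in\ZZ$. Indeed, $z$ and $z'$ have different histories, so shrinking $G$ would give the improvement that the procedure failed to find. Since $|\ZZ|\ge2$, it follows that there is $O_n\in\{O,O^c\}$ such that, for all $z\in\ZZ$, the system $\K^{(n)}$ $e'$-accepts $G(z,O_n)$ and not $G(z,O_n^c)$. Now $\K^{(n-1)}$ and $\K^{(n)}$ differ only at $\sigma_n$, and some history occurring in $\ZZ$ does not have $\sigma_n$ as a leaf. Hence $O_{n-1}=O_n$. But $O_0=O$ and $O_N=O^c$, a contradiction. This proves the claim.

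\smallskip
By Lemma~\ref{lem:partition}, for each clopen $O$, one of $O$ and $O^c$ is $(e-1)$-possible. So, by the claim, every $(e-2)$-possible set is $(e-1)$-possible. If $[w]$ is $(e-1)$-possible, then one of $[w0]$, $[w1]$ is $(e-2)$-possible by Lemma~\ref{lem:partition}, and only one by the claim. Thus there is a unique $y\in2^\N$ such that every $[y\res n]$ is $(e-1)$-possible. Being $(e-1)$-possible is a c.e.\ property, so $y$ is computable.

Let $V$ consist of all $(g,\xi,\eta)$ with $\xi\succeq\rho$ and $F(g,\xi)\not\prec y$. Suppose that $V$ is attainable from every $(g,\xi,\xi)$ with $\xi\succeq\rho$. Apply Lemma~\ref{lem:window} to $\beta$ and $z_0$, and delete the bad members of $G(h,\pi)$. They are small above $h$, so the resulting improvement has strength $e-1$. It puts $z_0$ in $[y\res n]^c$ for some $n$, contradicting the claim. So $V$ is not attainable from some such position, and Lemma~\ref{lem:avoid} gives a plain extension forcing $F(A,X)=y$ at $\rho$.
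\end{proof}

\section{The paths of $T$}\label{sec:paths}

We now show how to decide which paths of $T_A$ compute $A$. The first lemma defeats a functional on all paths through free leaves at once.

\begin{lemma}\label{lem:diagonal}
Let $p$ be a condition and $\Gamma$ a Turing functional. There is a plain extension $q$ such that $\Gamma(C)\ne A$ whenever $A\in[q]$ and $C\in[T_A]$ passes through a free leaf of the stem of $p$.
\end{lemma}
\begin{proof}
Let $h$ be the stem, and call a node \emph{relevant} if it extends a free leaf of $h$. For a successor $g$ of $h$, let $W_g$ be the set of nodes $\tau$ such that $\Gamma$, with oracle $\tau$, outputs $g$ on input $t_1$ within $|\tau|$ steps. These sets are pairwise disjoint and closed under extension. Say that a node $\tau$ \emph{predicts} $g$ if, on some level, $W_g$ is large above $\tau$. The same then holds on all later levels. Hence:
\begin{equation}\label{eq:predict}
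\text{if $\tau$ does not predict $g$, its successors that predict $g$ form a small set.}
\end{equation}

For each relevant $\tau$ of height $t_1$ that predicts some history, choose such a history $g_\tau$. Choose also a leaf $f(\tau)\ne\tau$ of $g_\tau$ above the same leaf of $h$ as $\tau$. The graph with edges $\{\tau,f(\tau)\}$ is $3$-colorable, since each subgraph has no more edges than vertices and so has a vertex of degree at most $2$. Above each free leaf of $h$, some color class is large. By (C4) and (C5), $h$ has a non-bad straight successor $g$ whose leaves above each free leaf have a single color. If $\tau$ is a relevant leaf of $g$ and $g_\tau$ is defined, then $g_\tau\ne g$, as otherwise $\tau$ and $f(\tau)$ would have the same color.

Let $W^*$ be the set of nodes that predict $g$. Above each relevant leaf $\tau$ of $g$, the complement of $W^*$ is large on all sufficiently high levels. If $g_\tau$ is defined, this is because $W_{g_\tau}$ is disjoint from $W^*$. If not, it is because $W^*$ is small above $\tau$ on every level, by \eqref{eq:predict}. Using a full block, we find a non-bad straight extension $g'$ of $g$ with no relevant leaf in $W^*$.

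Consider the property of being non-bad and having no relevant leaf in $W^*$. By \eqref{eq:predict} and (C5), if a history has this property, then its successors that lack it form a $1$-negligible set. Hence the event that the history has a relevant leaf in $W_g$ is not attainable from any position on $g'$. Apply Lemma~\ref{lem:avoid}. For $A\in[q]$ we have $A\res t_1=g$, while no relevant node of $T_A$ lies in $W_g$.
\end{proof}

The second lemma codes $A$ into the paths given by a name, at the price of tying leaves. For $A\in[p]$, call a path of $T_A$ \emph{tied in $p$} if it passes through a tied leaf of $A\res t$ at every level $t$. By (C2), it is enough that this holds at infinitely many levels. In particular, plain extensions do not change the tied paths.

\begin{lemma}\label{lem:tie}
Let $p$ have stem $h_0$, let $F$ be a name at an active root $\rho$, and put $\sigma_0:=T_{h_0}(F(h_0,\rho))$. Suppose that all leaves of $h_0$ extending $\sigma_0$ are free. Then $p$ has an extension $q$, with the same stem and active roots, such that:
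\begin{enumerate}
\item every leaf that is tied in $q$ but not in $p$ extends $\sigma_0$;
\item $q$ forces at $\rho$ that $T_A(F(A,X))$ computes $A$;
\item for $A\in[q]$, every path that is tied in $q$ but not in $p$ has the form $T_A(F(A,X))$ for some $X\in[S_A]$ extending $\rho$.
\end{enumerate}
\end{lemma}
\begin{proof}
At a level $t$, take a full block so long that all values of $F$ at its end have length at least $t$. Apply Lemma~\ref{lem:partition} once for each slot above $\rho$ and each of the first $t$ bits. We obtain a block $(G,\K)$ of strength $e:=d(t)-M_t^2\ge M_t$ and, for each slot $z=(h,\pi,i)$ above $\rho$, a string $w_z\in2^t$ with $w_z\preceq F(g,g[i])$ for all $g\in G(h,\pi)$. Call the nodes $T_h(w_z)$ the \emph{selected} leaves of $h$. They extend $\sigma_0$, so they are free in $p$.

Let $\sigma$ be a selected leaf of some history $h$. Singletons are $\K_\sigma$-small, because every $\K$-box for $h$ contains a history, and that history has at least two leaves above $\sigma$. Hence a minimal $\K_\sigma$-large set is $2$-small. As $r_e\ge2M_t$, we can successively choose pairwise disjoint minimal large sets $U_{\sigma,h'}$, one for each $h'\in H_t$.

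Keep $g\in G(h,\pi)$ only if, for each selected leaf $\sigma$ of $h$, the leaves of $g$ above $\sigma$ lie in $U_{\sigma,h}$. Declare the selected leaves of $h$ tied. Any $\K$-box on the remaining free leaves is completed to an old $\K$-box by the sets $U_{\sigma,h}$. So the block still has strength $e$ for the new labelling.

Let $q$ be the fusion of these blocks, with the new labelling. We must check (C2). Let $g$ be a successor of $h$ in $q$, with pattern $\pi$, and let $z'$ be a slot of $g$ above the bud $g[i]\succeq\rho$. By monotonicity of $F$,
\begin{equation}\label{eq:nested}
w_{(h,\pi,i)}\preceq F(g,g[i])\preceq w_{z'}.
\end{equation}
So every selected leaf of $g$ extends a selected leaf of $h$. Thus $q$ is a condition, and (1) holds.

For (2), let $C=T_A(F(A,X))$ and let $t<t'$ be consecutive levels of $q$. Then $C\res t$ is a selected leaf of $A\res t$. Hence $A\res t$ is the unique $h$ with $C\res t'\in U_{C\res t,h}$.

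For (3), such a path $C$ passes through a selected leaf at all sufficiently high levels $t$. By \eqref{eq:nested}, $A\res t$ then has a bud $\xi\succeq\rho$ with $T_A(F(A\res t,\xi))\prec C$. This property passes to the restrictions of $\xi$ to earlier levels, so K\H{o}nig's lemma provides $X$.
\end{proof}

\section{Strong minimal covers}

We are now ready to combine the lemmas.

\begin{theorem}\label{thm:main}
For every $Q\subseteq2^{<\N}$ there are a real $A_Q$ of minimal degree $\dg{a}$ and pairwise distinct minimal covers $\dg{b}_\alpha$ of $\dg{a}$, for $\alpha\in2^\N$, such that for every degree $\dg{c}>\dg{a}$ the following are equivalent:
\begin{enumerate}
\item $\dg{c}$ is a strong minimal cover of $\dg{a}$;
\item the degrees below $\dg{c}$ form a chain;
\item $\dg{a}$ does not cup to $\dg{c}$;
\item $\dg{c}=\dg{b}_\alpha$ for some $\alpha\in Q^\infty$.
\end{enumerate}
Moreover, $A_Q$ is uniformly computable from $Q\oplus\emptyset''$, and for every $\alpha$,
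\[ \dg{b}_\alpha\vee\deg(Q\oplus\emptyset'')=\deg(\alpha\oplus Q\oplus\emptyset''). \]
\end{theorem}
\begin{proof}
Fix effective lists $(\Phi_m)$ of the $\{0,1\}$-valued functionals of $(A,X)$, $(\Psi_m)$ of the $\{0,1\}$-valued functionals of $A$ alone, and $(\Gamma_m)$ of all functionals of one oracle. We build a sequence of conditions, each extending the preceding one, starting with the initial condition. At the beginning of stage $s$, the active roots are indexed as $\rho_u$ for $u\in2^s$. Until the last step of the stage there is exactly one active root above each $\rho_u$, which we call the root $u$.

To \emph{code} a name $F$ at an active root $\rho$ during stage $s$ means the following. Ask whether there are a non-bad $h\in P$ and a bud $\xi\succeq\rho$ of $h$ such that all leaves of $h$ extending $T_h(F(h,\xi))$ are free. If so, make a plain restriction to $h$ with $\xi$ active, apply Lemma~\ref{lem:diagonal} to $\Gamma_0,\dots,\Gamma_s$, and then apply Lemma~\ref{lem:tie} to $F$. If not, do nothing. In the latter case the current condition already forces at $\rho$ that the path $T_A(F(A,X))$ is tied.

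Stage $s$ has four steps.
\begin{enumerate}
\item[(a)] For each $u\in2^s$ and $m\le s$, apply Lemma~\ref{lem:total} to $\Phi_m$ at the root $u$. If this yields a name $F$, apply Lemmas~\ref{lem:cover} and~\ref{lem:separate} to it, and apply Lemma~\ref{lem:distinct} to it and each other active root. If in addition $u\in Q$, code $F$.
\item[(b)] Apply Lemma~\ref{lem:total} to $\Psi_s$ at the root $0^s$. If this yields a name, apply Lemma~\ref{lem:separate} to it and code it.
\item[(c)] Apply Lemma~\ref{lem:diagonal} to $\Gamma_0,\dots,\Gamma_s$.
\item[(d)] Restrict to a non-bad successor of the stem with exactly two buds above each active root $u$. Make these the active roots $\rho_{u0}$ and $\rho_{u1}$.
\end{enumerate}
Let $A=A_Q$ be the unique infinite history that lies in $[p]$ for all conditions $p$ of the construction. Put $X_\alpha:=\bigcup_s\rho_{\alpha\res s}$, $\dg{a}:=\deg(A)$ and $\dg{b}_\alpha:=\deg(A\oplus X_\alpha)$.

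A path of $S_A$ that is not one of the $X_\alpha$ extends a frozen root of some condition, and so is computable in $A$. By Lemma~\ref{lem:distinct}, $X_{\alpha'}\not\leT A\oplus X_\alpha$ for $\alpha\ne\alpha'$. So the degrees $\dg{b}_\alpha$ are distinct and strictly above $\dg{a}$. By Lemma~\ref{lem:cover}, they are minimal covers of $\dg{a}$.

\smallskip
\textbf{Claim 1:} A path $C$ of $T_A$ computes $A$ iff it is tied in some condition of the construction. In this case $C=T_A(F(A,X))$, where $F$ is a name to which Lemma~\ref{lem:tie} was applied and $X\in[S_A]$ extends the root at which it was applied.

Only Lemma~\ref{lem:tie} creates tied paths. By its items (3) and (2), every tied path has the stated form and computes $A$.

Conversely, let $\Gamma_m(C)=A$, and let $p$ be the condition at the beginning of stage $m$. Suppose that $C$ passes through a leaf that is free in $p$, of height $t$. Consider a later application of Lemma~\ref{lem:diagonal} to $\Gamma_m$ in step~(c), at which the stem has height at least $t$. The leaf of that stem on $C$ must be tied. Since it is free in $p$, it was tied while some name was being coded at a stage $s\ge m$. By Lemma~\ref{lem:tie}(1), $C$ extends the node $T_h(F(h,\xi))$ found in that coding. But during the coding, Lemma~\ref{lem:diagonal} was applied to $\Gamma_m$ while all leaves above this node were still free. So $\Gamma_m(C)\ne A$, a contradiction.

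\smallskip
\textbf{Claim 2:} Let $R=A$, or let $R=A\oplus X_\alpha$ with $\alpha\in Q^\infty$. Then every noncomputable $Y\leT R$ computes $A$.

We may assume that $Y\in2^\N$. By Lemma~\ref{lem:separate}, $Y$ computes an infinite subset of $T_A$. By Lemma~\ref{lem:subset}, it suffices to show that every path $C\leT R$ of $T_A$ computes $A$. Write $C=T_A(Z)$, so that $Z\leT R$. If $R=A$, a name for $Z$ was coded in step~(b). Otherwise $Z=\Phi_m(A,X_\alpha)$ for some $m$, and a name for $Z$ was coded in step~(a) of any stage $s\ge m$ with $\alpha\res s\in Q$. If Lemma~\ref{lem:tie} was applied in that coding, then $C$ computes $A$ by its item (2). If not, $C$ was already tied, and Claim~1 applies.

\smallskip
We now prove $(3)\Rightarrow(4)$. Let $Z\in2^\N$ have degree $\dg{c}$. The paths $C_n:=T_A(0^n1Z)$ are pairwise distinct, and $A\oplus C_n$ has degree $\dg{c}$. By (3), each $C_n$ has degree $\dg{c}$ and so computes $A$. By Claim~1, $C_n=T_A(F_n(A,X))$ for a coded name $F_n$ and a path $X$ above its root. Since $C_n\not\leT A$, we have $X=X_\alpha$ for some $\alpha$, and $F_n$ was not coded in step~(b). So $F_n$ was coded in step~(a) of a stage $s$ with $\alpha\res s\in Q$. From $\dg{a}<\dg{c}\le\dg{b}_\alpha$ we get $\dg{c}=\dg{b}_\alpha$, so $\alpha$ does not depend on $n$. Hence the names $F_n$ are pairwise distinct. Each stage codes only finitely many names, so $\alpha\in Q^\infty$.

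The degree $\dg{a}''$ is not a minimal cover of $\dg{a}$, so $\dg{a}$ cups to it by the implication just proved. Hence $\dg{a}\ne\dg{0}$, and $\dg{a}$ is minimal by Claim~2. For $\alpha\in Q^\infty$, Claim~2 shows that the degrees below $\dg{b}_\alpha$ are $\dg{0}$, $\dg{a}$ and $\dg{b}_\alpha$. This gives $(4)\Rightarrow(1)$. The implications $(1)\Rightarrow(2)\Rightarrow(3)$ are immediate.

It remains to check the complexity. Badness, attainability and prediction are uniformly $\Sigma^0_1$. Each case distinction asks whether one of these properties holds of a given finite object, whether some finite object lacks it, or whether the procedure in Lemma~\ref{lem:separate} halts at every level. The oracle $\emptyset''$ answers these questions and finds the witnesses, including the point at which that procedure gets stuck. From these data we compute an index for the next condition. So $A$ and the map $u\mapsto\rho_u$ are uniformly computable from $Q\oplus\emptyset''$. Given this map, $\alpha$ and $X_\alpha$ compute each other.
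\end{proof}

\subsection{Complexity and number of covers}

For a tree $J\subseteq\N^{<\N}$, let
\[ Q_J:=\{0^{n_0}1\cdots0^{n_{k-1}}1 : (n_0,\dots,n_{k-1})\in J\}. \]
The map $f\mapsto0^{f(0)}10^{f(1)}1\cdots$ is a bijection from $[J]$ to $Q_J^\infty$ that preserves Turing degrees. So the strong minimal covers of $\deg(A_{Q_J})$ correspond to the paths of $J$. This yields our answer to Spector's problem.

\begin{corollary}\label{cor:complete}
The set of reals whose degree has a strong minimal cover is complete analytic. The set of reals whose degree has the cupping property is complete coanalytic. No Borel set separates these two sets, even among the reals of minimal degree.
\end{corollary}
\begin{proof}
Quantifiers over the degrees below a given real are number quantifiers, so the first set is analytic and the second is coanalytic. The map $J\mapsto A_{Q_J}$ is computable relative to $\emptyset''$, hence continuous, and its values have minimal degree. It sends the ill-founded trees into the first set and the well-founded trees into the second. The two sets are disjoint, so all three statements follow.
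\end{proof}

\begin{corollary}\label{cor:number}
For a cardinal $\kappa$, the following are equivalent:
\begin{enumerate}
\item some degree has exactly $\kappa$ strong minimal covers;
\item some minimal degree below $\dg{0}''$ has exactly $\kappa$ strong minimal covers;
\item $\kappa\le\aleph_0$ or $\kappa=2^{\aleph_0}$.
\end{enumerate}
\end{corollary}
\begin{proof}
For $(3)\Rightarrow(2)$, use a computable tree $J$ with exactly $\kappa$ paths. The implication $(2)\Rightarrow(1)$ is trivial. For $(1)\Rightarrow(3)$, the reals whose degree is a strong minimal cover of a given degree form a Borel set, and every degree is countable.
\end{proof}

In contrast, every Turing degree has $2^{\aleph_0}$ minimal covers, and a Weihrauch degree has at most one strong minimal cover. The last assertion of Theorem~\ref{thm:main}, applied to the computable trees mentioned in the introduction, also controls the complexity of the covers.

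\begin{corollary}\label{cor:hyp}
Some minimal degree below $\dg{0}''$ has a strong minimal cover but no hyperarithmetical one. For each computable ordinal $\gamma\ge2$, some minimal degree below $\dg{0}''$ has a unique strong minimal cover $\dg{b}$, and $\dg{b}\vee\dg{0}''=\dg{0}^{(\gamma)}$. \qed
\end{corollary}

An ideal $\mathcal{I}$ of Turing degrees is a \emph{$\beta$-model} if every ill-founded tree on $\N$ with degree in $\mathcal{I}$ has a path with degree in $\mathcal{I}$.

\begin{corollary}\label{cor:beta}
For an ideal $\mathcal{I}$ containing $\dg{0}''$, the following are equivalent:
\begin{enumerate}
\item every member of $\mathcal{I}$ that has a strong minimal cover has one in $\mathcal{I}$;
\item $\mathcal{I}$ is a $\beta$-model.
\end{enumerate}
\end{corollary}
\begin{proof}
Assume (1), and let $J$ be an ill-founded tree with degree in $\mathcal{I}$. Then $\deg(A_{Q_J})\in\mathcal{I}$, so $\dg{b}_\alpha\in\mathcal{I}$ for some $\alpha\in Q_J^\infty$. By the last assertion of Theorem~\ref{thm:main}, $\deg(\alpha)\in\mathcal{I}$, and $\alpha$ computes a path of $J$.

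Conversely, let $\deg(A)\in\mathcal{I}$ have a strong minimal cover. The statement that $\deg(Z)$ is such a cover is arithmetical in $A$ and $Z$. By Kleene's normal form theorem, there is an ill-founded $A$-computable tree each of whose paths computes such a $Z$. So (2) implies (1).
\end{proof}

Having a strong minimal cover is an $\exists\forall$ property in the language of partial orders. Hence an ideal containing $\dg{0}''$ can be a $\Sigma_2$-elementary substructure of the Turing degrees only if it is a $\beta$-model.

\section{Open questions}

For the degrees built in Theorem~\ref{thm:main}, every failure of cupping is a strong minimal cover. So the theorem does not settle the following question from \cite{Lewis}.

\begin{open}
Does every degree have either a strong minimal cover or the cupping property?
\end{open}

Spector's problem has an arithmetical solution for the c.e.\ degrees \cite{Ish}, while the examples of Corollaries~\ref{cor:number} and~\ref{cor:hyp} lie below $\dg{0}''$. This leaves the degrees below $\dg{0}'$.

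\begin{open}
Can a degree below $\dg{0}'$ have exactly one strong minimal cover? Can it have strong minimal covers, none of them hyperarithmetical?
\end{open}

By Theorem~\ref{thm:main}, there are chains with two and with three elements that are maximal among the linearly ordered initial segments of the Turing degrees.

\begin{open}
What are the order types of the maximal linearly ordered initial segments of the Turing degrees?
\end{open}

\end{document}
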